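# A short proof of the sharp bound for curves intersecting at most $k$ times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greene proved that a set of pairwise non-homotopic simple loops on a closed orientable surface of genus $g$, any two of which meet at most $k$ times, has size $O_k(g^{k+1}\log g)$. We give a short elementary proof by counting paths in a trivalent graph. The proof also removes the logarithm, and so gives the order of growth $g^{k+1}$ that Greene conjectured.

## 1. Introduction

Let $S$ be a connected orientable surface of finite type with Euler characteristic $\chi<0$, and let $k\ge 0$ be an integer. A *$k$-system* on $S$ is a set of simple loops, no two of which are homotopic or meet in more than $k$ points. Juvan, Malnič and Mohar [JMM] began the study of how large a $k$-system can be.

**Previous results.** Przytycki [P] showed that the answer to the analogous question for arcs has order $|\chi|^{k+1}$, and deduced the bound $O_k(|\chi|^{k^2+k+1})$ for loops. After improvements by Aougab, Biringer and Gaster [ABG] and by Greene [G1], Greene proved the bound
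$$O_k(g^{k+1}\log g)$$
on the closed surface $S_g$ of genus $g$ [G2, Theorem 3]. He also constructed $k$-systems on $S_g$ whose size has order $g^{k+1}$ [G2, Proposition 4], and conjectured that this order is optimal [G2, Conjecture 1].

Aougab and Gaster [AG] proved the conjecture for $k=1$, with the bound $2016|\chi|^2+338|\chi|$, by extending Przytycki's hyperbolic geometry to closed curves. They expect their strategy to work for all $k$ and defer this to a later paper. For $k\ge2$, Greene's bound is the best that I know of, and I know of no other proof of it.

**What is new.** We prove the following.

**Theorem.** *Put $n=6|\chi|+6$ and $C=(2k^2+1)\,2^{2k^2+1}$. Every $k$-system $\Gamma$ on $S$ satisfies*
$$|\Gamma|\le 1+2n+n\sum_{j=1}^{k}(Cn)^j .$$
*In particular, $|\Gamma|=O_k(|\chi|^{k+1})$.*

This contains Greene's main theorem and his bound $O_k(g^{k+1})$ on the number of loops that meet a given one [G2, Theorem 2]. Together with his construction, it proves his conjecture for every $k$. For $k=1$ it gives $864|\chi|^2+O(|\chi|)$.

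Greene's proof combines Przytycki's theorem on arcs, Scott's theorem that surface groups are LERF, a count of homomorphisms to alternating groups, an average over finite covers, and a probabilistic selection theorem from [G1]. We use none of these. After a standard translation of loops into paths in a graph, the proof uses only the pigeonhole principle and the count of leaves in a binary tree.

**The idea.** Draw the loops as closed paths in a trivalent graph. A path can be entered from the left or right, and exited to the left or right. Call it *strong* if the loops realize all four combinations. There are almost as many strong paths as loops.

Consider two strong paths with the same first edge and the same last edge, neither a prefix or suffix of the other. We can choose their entrances to force a crossing at the start, and their exits to force a crossing at the end. Apart from degenerate cases, which cost a constant factor, this settles $k=1$. For larger $k$ we repeatedly pass to the places where strong paths branch apart. Each pass costs a factor $O_k(|\chi|)$ and forces one more crossing.

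**Sources of ideas.** Reading intersections from common subwords is classical; see Cohen and Lustig [CL]. Left-special and strong (bispecial) words, and the tree they form, come from combinatorics on words; see Cassaigne [Ca]. The passage to branch points is a combinatorial version of Przytycki's induction with nibs and slits [P]. Aougab and Gaster [AG] also sort their objects into boundedly many types in order to handle prefixes.

## 2. Loops as words

It suffices to treat finite $\Gamma$. Discard the null-homotopic loop if there is one; this accounts for the term $1$ in the Theorem. Replace punctures by boundary components. If $S$ is closed, remove a small open disc that misses the loops. The loops still form a $k$-system.

Now $S$ is a thickening of a finite trivalent graph $G$, possibly with loops and multiple edges. An Euler characteristic count shows that $G$ has at most $n$ directed edges. We call them *letters*. A *word* is a nonempty finite edge path in $G$ without backtracking, and $|w|$ is its length. Prefixes and suffixes are always nonempty.

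Orient $S$. A word $w$ has two extensions by one letter at its end: $wL$ exits to the left and $wR$ exits to the right. It also has two extensions at its start: $Lw$ enters from the left and $Rw$ enters from the right. At both ends, left and right are as seen when travelling along $w$. For a side $s\in\{L,R\}$, write $\bar s$ for the other side.

Orient each $\gamma\in\Gamma$. It is homotopic to a closed edge path without backtracking, of length $|\gamma|$, say. Repeating this path gives a periodic sequence of letters $(\gamma_i)_{i\in\mathbb Z}$. A simple loop that is not null-homotopic is not a proper power [FM, Proposition 1.4]. So $|\gamma|$ is the least period, and the sequences of different loops are not shifts of one another. A word *occurs in* $\gamma$ if it is a block of consecutive letters of this sequence. It *occurs* if it occurs in some loop of $\Gamma$.

A *crossing* of $\alpha,\beta\in\Gamma$ is a pair $(i,j)\in\mathbb Z/|\alpha|\times\mathbb Z/|\beta|$ with the following property. For some word $w$, one of $LwR$ and $RwL$ occurs in $\alpha$ and the other occurs in $\beta$, with the last letter of $w$ at positions $i$ and $j$ respectively.

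**Lemma 1.** *Any $\alpha,\beta\in\Gamma$, equal or not, have at most $k$ crossings.*

*Proof.* The universal cover of $S$ is a thickened planar tree, and adding the ends of the tree makes it a closed disc. Each lift of a loop has the same two ends as a directed line in the tree that spells the sequence of the loop.

Given a crossing, choose lifts $\tilde\alpha,\tilde\beta$ whose lines $A,B$ run through the same lift of $w$ at the given occurrences. Then $A\cap B$ is exactly this segment, and $B$ arrives on one side of $A$ and departs on the other. So the ends of $A$ and $B$ alternate around the disc. Hence $\tilde\alpha$ and $\tilde\beta$ are distinct and meet. This is impossible if $\alpha=\beta$, since distinct lifts of a simple loop are disjoint.

If $\alpha\ne\beta$, project a point of $\tilde\alpha\cap\tilde\beta$ to a point $p\in\alpha\cap\beta$. As the loops are simple, $p$ determines the pair $(\tilde\alpha,\tilde\beta)$ up to a deck transformation. It therefore determines $(i,j)$, which records the positions of the last edge of $A\cap B$. So the crossings inject into $\alpha\cap\beta$. ∎

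The rest of the proof is combinatorial.

## 3. There are many strong words

A word $u$ is *left-special* if both $Lu$ and $Ru$ occur. It is *strong* if all four of
$$LuL,\quad LuR,\quad RuL,\quad RuR$$
occur. Strong words are left-special, and so are prefixes of left-special words. Let $\mathcal B$ be the set of strong words.

Two sequences with periods $p$ and $q$ that agree in $pq$ consecutive places agree everywhere. So only finitely many words are left-special, and only finitely many occur in two different loops.

A *fork* of a set of words $\mathcal A$ is a word $w$ such that each of $wL$ and $wR$ is a prefix of a member of $\mathcal A$. Let $F(\mathcal A)$ be the set of forks. We use two observations.

**(F1)** *A fork of a set of left-special words is strong.* Indeed, both $wL$ and $wR$ are then left-special.

**(F2)** *If $\mathcal A$ is a finite nonempty set of words with the same first letter, none a prefix of another, then $|F(\mathcal A)|=|\mathcal A|-1$.* Indeed, the prefixes of these words form a rooted tree in which each node has at most two children. The leaves are the members of $\mathcal A$, and the nodes with two children are the forks.

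**Lemma 2.** $|\Gamma|\le|\mathcal B|+2n$.

*Proof.* Let $\mathcal M$ be the set of left-special words $u$ such that neither $uL$ nor $uR$ is left-special. No member of $\mathcal M$ is a prefix of another. Sorting them by first letter and applying (F1) and (F2) gives $|\mathcal M|\le|\mathcal B|+n$.

Form a graph with vertex set $\Gamma$ and one edge for each $u\in\mathcal M$, joining a loop in which $Lu$ occurs to a loop in which $Ru$ occurs. We claim that loops in different components have no letter in common. Then there are at most $n$ components, so $|\Gamma|\le|\mathcal M|+n$ and the lemma follows.

If the claim fails, then for some component $X$ there is a word that occurs both in a loop of $X$ and in a loop outside $X$. Let $u$ be a longest such word, and choose sides $s,t$ so that $sut$ occurs in a loop of $X$. By maximality, every occurrence of $u$ outside $X$ extends to $\bar s u\bar t$. By maximality again, every occurrence inside $X$ extends to $sut$. Thus $u\in\mathcal M$, and its edge joins $X$ to a loop outside $X$. This is a contradiction. ∎

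## 4. Sorting strong words into types

This section disposes of the degenerate cases mentioned in the introduction.

**Lemma 3.** *Let $v$ be a strong word and $e$ a letter. At most $2k^2$ proper prefixes of $v$ are strong and end in $e$. Likewise, at most $2k^2$ proper suffixes of $v$ are strong and begin with $e$.*

*Proof.* Let $U$ be the set of strong words $u$ that end in $e$ and for which $uL$ is a prefix of $v$. We show that $|U|\le k^2$. The lemma then follows by symmetry: we may exchange left and right, and we may reverse all loops and words.

Assume $U\neq\emptyset$. We first pick the member of $U$ that comes from farthest to the left. Encode each member by walking backwards from its last letter, recording the side from which each earlier letter enters, and finishing with the symbol $*$. Let $x\in U$ have the lexicographically least code, where $L<*<R$.

Let $u\in U$, and let $w$ be the longest common suffix of $x$ and $u$. Then
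$$Lx\text{ ends with }Lw,\qquad Ru\text{ ends with }Rw. \tag{1}$$
This is clear if $u=x$. Otherwise the codes first differ just after $w$ has been read. At that place the code of $x$ has $L$ or $*$, and the code of $u$ has $*$ or $R$. A $*$ there means that the word equals $w$, so (1) holds in each case.

Since $x$ is strong, $LxR$ occurs in some loop $\alpha$. Consider any occurrence of $Rv$ in a loop $\beta$. For each $u\in U$ it begins with $RuL$, so by (1) the loops $\alpha$ and $\beta$ have a crossing at the position of $\beta$ where this copy of $u$ ends. By Lemma 1, the lengths $|u|$, for $u\in U$, lie in at most $k$ residue classes modulo $|\beta|$.

Apply this to a loop $\beta$ in which $RvL$ occurs and to a loop $\beta'$ in which $RvR$ occurs. If $|U|>k^2$, then two members of $U$ have lengths differing by a common multiple $d$ of $|\beta|$ and $|\beta'|$, with $0<d<|v|$. By periodicity, the letter following $v$ in either loop is the $(|v|+1-d)$-th letter of $v$. This gives $vL=vR$, a contradiction. ∎

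The *type* of a strong word $v$ consists of:

- its first letter $f$ and its last letter $e$;
- the list, in order, of the sides to which $v$ turns after each of its proper strong prefixes that end in $e$;
- the number of its proper strong suffixes that begin with $f$.

By Lemma 3, there are fewer than $2^{2k^2+1}$ possibilities for the list and at most $2k^2+1$ for the number. So there are at most $Cn^2$ types, and at most $Cn$ with a given first letter.

**Lemma 4.** *Let $\mathcal A$ be a set of strong words of one type, with last letter $e$. Then no member of $\mathcal A$ is a prefix or a suffix of another, and no fork of $\mathcal A$ ends in $e$.*

*Proof.* Let $u,v\in\mathcal A$. If $u$ were a proper prefix of $v$, the list of $v$ would be longer than that of $u$. If $u$ were a proper suffix of $v$, the suffix count of $v$ would exceed that of $u$.

Finally, suppose that $u$ begins with $wL$, that $v$ begins with $wR$, and that $w$ ends in $e$. By (F1), $w$ is strong. The two lists then agree before the entry for $w$ and differ at that entry, a contradiction. ∎

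## 5. Proof of the Theorem

Let $\mathcal A_1$ be a largest subset of $\mathcal B$ whose members have one type. Given $\mathcal A_j$, its forks are strong by (F1), and they share their first letter. Let $\mathcal A_{j+1}$ be a largest subset of $F(\mathcal A_j)$ whose members have one type. These sets may be empty. The count of types, Lemma 4 and (F2) give
$$|\mathcal B|\le Cn^2\,|\mathcal A_1|,\qquad |\mathcal A_j|\le 1+|F(\mathcal A_j)|\le 1+Cn\,|\mathcal A_{j+1}|. \tag{2}$$
We show that $\mathcal A_{k+1}$ is empty. Then (2) gives $|\mathcal B|\le n\sum_{j=1}^k(Cn)^j$, and the Theorem follows from Lemma 2.

Suppose instead that $z\in\mathcal A_{k+1}$. For $1\le j\le k+1$, let $e_j$ be the last letter of the words in $\mathcal A_j$. If $i>j$, then each member of $\mathcal A_{i-1}$ is a prefix of a member of $\mathcal A_j$, so
$$\mathcal A_i\subseteq F(\mathcal A_{i-1})\subseteq F(\mathcal A_j).$$
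By Lemma 4, the letters $e_1,\dots,e_{k+1}$ are therefore distinct.

Say that two words *cross at* a letter $e$ if, for some word $w$ ending in $e$, one contains $LwR$ and the other contains $RwL$.

**Claim.** *For each $j=k+1,k,\dots,1$ there are $u,v\in\mathcal A_j$ and a side $s$ such that the words $Lu\bar s$ and $Rvs$ begin with $LzR$ and $RzL$ respectively, and cross at each of $e_j,\dots,e_{k+1}$.*

For $j=k+1$, take $u=v=z$ and $s=L$.

Suppose that $u,v,s$ work for $j+1$. Since $u$ and $v$ are forks of $\mathcal A_j$, there are $u',v'\in\mathcal A_j$ beginning with $u\bar s$ and $vs$ respectively. They are distinct, because they begin with $zR$ and $zL$. Both end in $e_j$, and by Lemma 4 neither is a suffix of the other. So, if $w$ is their longest common suffix, there is a side $t$ such that $u'$ ends with $tw$ and $v'$ ends with $\bar tw$.

The words $Lu'\bar t$ and $Rv't$ end with $tw\bar t$ and $\bar twt$, so they cross at $e_j$. They extend the previous pair of words, so they also cross at $e_{j+1},\dots,e_{k+1}$. This proves the Claim.

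Now take $j=1$. As $u$ and $v$ are strong, $Lu\bar s$ occurs in some loop $\alpha$ and $Rvs$ occurs in some loop $\beta$. Hence $\alpha$ and $\beta$ have crossings at positions carrying the letters $e_1,\dots,e_{k+1}$. These letters are distinct, so the $k+1$ crossings are distinct. This contradicts Lemma 1. ∎
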